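\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Claim}[Theorem]{Claim}

\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}\def\DD{{\mathbb D}}\def\SS{{\mathbb S}}
\def\cD{{\mathcal D}}\def\cO{{\mathcal O}}\def\cA{{\mathcal A}}
\def\mm{{\mathfrak m}}\def\ii{{\mathrm i}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Multiplier rigidity and generic non-linearizability for rotated germs and circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Cremer's non-linearization theorem from rational maps to arbitrary holomorphic germs. For every nonzero germ $g=O(z^2)$, the map $\lambda z+g(z)$ is non-linearizable for generic $\lambda$ on the unit circle. The same holds for $\lambda f(z)$, where $f$ is tangent to the identity, with exactly the exceptions $f(z)=z(1-cz^n)^{-1/n}$. This decides, for both families, the non-degeneracy hypothesis in the theorem of Avila, Buff and Ch\'eritat on smooth Siegel disks. We also show that along an analytic path of circle diffeomorphisms through a rotation, all but countably many members generate a devil's staircase, unless the path consists of finite covers of M\"obius maps. The proofs determine the multipliers of $\ell$-adic fixed points.
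\end{abstract}

\tableofcontents

\section{Introduction}

Let $F(z)=\lambda z+O(z^2)$ be a holomorphic germ at $0\in\CC$ whose multiplier $\lambda$ lies on the unit circle $\SS^1$. Denote by $F^q$ its $q$-th iterate, and write $e(x)=\exp(2\pi\ii x)$. The germ is \emph{linearizable} if it is holomorphically conjugate near $0$ to $z\mapsto\lambda z$. When $\lambda$ is a root of unity of order $q$, this happens exactly when $F^q=\id$. In that case we call $F$ \emph{degenerate}, and otherwise \emph{parabolic}. A property is \emph{generic} if it holds on a dense $G_\delta$ subset of $\SS^1$.

There are two usual ways to vary the multiplier of a given germ:
$$
\lambda z+g(z)\quad\text{with } g=O(z^2),
\qquad\text{and}\qquad
\lambda f(z)\quad\text{with } f=z+O(z^2).
$$
By Siegel's theorem \cite{Si}, almost every member of either family is linearizable. Cremer \cite{Cr} showed that for rational maps of degree at least two a generic multiplier is not linearizable; see \cite[\S11]{Mi}. Generic non-linearizability follows as soon as the parabolic parameters are dense. This density is automatic for rational maps of degree at least two and for non-affine entire maps, because no iterate of such a map is the identity.

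For an arbitrary germ no such global reason is available. This paper determines all germs for which the density of parabolic parameters fails, and treats a related problem for circle diffeomorphisms.

\subsection{Holomorphic germs of $(\CC,0)$}

Avila, Buff and Ch\'eritat \cite{ABC} call a family \emph{non-degenerate} if its non-linearizable parameters are dense. They prove that every non-degenerate Lipschitz family contains Siegel disks with $C^\infty$ boundary. They also show that a degenerate analytic family is, on some interval, conjugate to the family of rotations by a varying change of coordinates \cite[Appendix A]{ABC}. This leaves open which germs $g$ and $f$ produce such a family. The general divergence theorems of Il'yashenko \cite{Il}, Yoccoz \cite{Yo} and P\'erez-Marco \cite{PM} go in another direction: they fix the multiplier and vary the nonlinear terms.

The first family has no nonlinear exceptions.

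\begin{Theorem}\label{thm:additive}
Let $g=O(z^2)$ be a holomorphic germ, not identically zero. Then $\lambda z+g(z)$ is parabolic for a dense set of roots of unity $\lambda$, and is non-linearizable for generic $\lambda\in\SS^1$.
\end{Theorem}

The second family does have exceptions. For $n\ge1$ and $c\in\CC$, put
\begin{equation}\label{eq:model}
f_{n,c}(z)=z\,(1-cz^n)^{-1/n}.
\end{equation}
In the coordinate $z^n$ this is a M\"obius map.

\begin{Theorem}\label{thm:multiplicative}
Let $f=z+O(z^2)$ be a holomorphic germ. Exactly one of the following holds.
\begin{enumerate}
\item $f=f_{n,c}$ for some $n$ and $c$. Then $\lambda f$ is linearizable whenever $\lambda^n\ne1$.
\item $\lambda f$ is parabolic for a dense set of roots of unity $\lambda$, and is non-linearizable for generic $\lambda\in\SS^1$.
\end{enumerate}
\end{Theorem}

\begin{Remark}\ 
\begin{enumerate}
\item Nothing is assumed about the analytic continuation of the germ, which may have a natural boundary. The density of parabolic parameters holds even for divergent series; see Theorem \ref{thm:formal}.
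\item Outside the listed exceptions, both families contain Siegel disks with smooth boundary, and the linearizing map cannot be continued analytically in $\lambda$ across any point of $\SS^1$; see Corollary \ref{cor:dynamics}. For the continuation across $\SS^1$ in the weaker, monogenic sense, see Carminati and Marmi \cite{CM}.
\item The mechanism is arithmetic. A root of unity $\zeta$ of prime order $\ell$ is $\ell$-adically close to $1$, wherever it lies on $\SS^1$. The germ with multiplier $\zeta$ therefore has $\ell$-adic fixed points near $0$. If it has finite order, their multipliers must equal those of the model \eqref{eq:model}. This yields a differential equation for the germ.
\end{enumerate}
\end{Remark}

\subsection{Arnold tongues on $\RR/\ZZ$}

We identify an orientation-preserving circle diffeomorphism with a lift $h\colon\RR\to\RR$, and denote its rotation number by $\rho(h)\in\RR$. The function $t\mapsto\rho(h+t)$ is continuous and non-decreasing. It is a \emph{devil's staircase} if it is locally constant on a dense open set. This phenomenon was studied by Arnold \cite{Ar} and Herman \cite[Chapter III]{He}. It occurs for generic $h$, and whenever $h-\id$ extends to a non-constant entire function.

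We call $h$ an \emph{$n$-fold cover of a M\"obius map} if $e(nh(x))=M(e(nx))$ for some automorphism $M$ of the unit disk $\DD$. For such $h$, plateaus can occur only at rotation numbers in $\frac1n\ZZ$. Among analytic deformations of a rotation, these maps are the only persistent obstruction.

\begin{Theorem}\label{thm:circle}
Let $U\subset\RR$ be an open interval containing $0$. Let $\{h_\sigma\}_{\sigma\in U}$ be circle diffeomorphisms such that $h_\sigma(x)$ is real analytic in $(\sigma,x)$ and $h_0$ is a rotation. Exactly one of the following holds.
\begin{enumerate}
\item For some $n\geq 1$, every $h_\sigma$ is an $n$-fold cover of a M\"obius map.
\item For all but countably many $\sigma\in U$, the function $t\mapsto\rho(h_\sigma+t)$ is a devil's staircase.
\end{enumerate}
\end{Theorem}

\begin{Remark}\ 
\begin{enumerate}
\item The proof extracts a formal germ from the leading Fourier terms of $h_\sigma$. Such a passage from circle maps to germs was used by Buff, Fagella, Geyer and Henriksen \cite{BFGH} for the standard family, and by Banerjee \cite{Ba} to compute widths of tongues.
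\item We do not decide whether an individual diffeomorphism, other than a cover of a M\"obius map, can fail to generate a devil's staircase.
\end{enumerate}
\end{Remark}

\section{Preliminary notions and tools}

\subsection{Formal germs and the M\"obius models}

We treat the two families together. Fix $k\in\ZZ$ and a nonzero formal series $g\in z^2\CC[[z]]$, and write
\begin{equation}\label{eq:family}
F_\lambda(z)=\lambda z+\lambda^kg(z),\qquad
g(z)=z\,u(z),\qquad u(z)=\sum_{j\ge1}a_jz^j.
\end{equation}
Let $n$ be the least index with $a_n\ne0$. The case $k=0$ is $\lambda z+g$, and the case $k=1$ is $\lambda f$ with $f=z+g$.

\begin{Definition}
A root of unity $\lambda$ of order $q$ is \emph{degenerate} for the family \eqref{eq:family} if $F_\lambda^q=\id$, and \emph{parabolic} otherwise. The family is \emph{exceptional} if $k=1$ and $z+g=f_{n,c}$ for some $c\ne0$.
\end{Definition}

A formal vector field $V(z)\partial_z$ is identified with the series $V$. Its pullback by an invertible series $F$ is $F^*V=(V\circ F)/F'$.

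\begin{Lemma}\label{lem:model}
We have $f_{n,c}\circ f_{n,c'}=f_{n,c+c'}$. If $\lambda^n\ne1$ and $b=c/(1-\lambda^n)$, then $f_{n,b}$ conjugates $\lambda f_{n,c}$ to $z\mapsto\lambda z$, and $\lambda f_{n,c}$ preserves the vector field $z(1-bz^n)$. If $\lambda^n=1$ and $c\ne0$, then $\lambda f_{n,c}$ is parabolic.
\end{Lemma}

\begin{proof}
The map $f_{n,c}$ subtracts $c$ from $z^{-n}$, which gives the first assertion. Also $f_{n,b}(\lambda z)=\lambda f_{n,b\lambda^n}(z)$. Hence
$$
f_{n,b}\circ(\lambda f_{n,c})=\lambda f_{n,b\lambda^n+c}=\lambda f_{n,b},
$$
and the pullback of the vector field $z$ by $f_{n,b}$ is $z(1-bz^n)$. If $\lambda^n=1$ and $\lambda$ has order $q$, then $(\lambda f_{n,c})^q=f_{n,qc}$.
\end{proof}

The next computation will be used in positive characteristic. There it gives the simplest case of Sen's congruence for ramification numbers \cite{Se}.

\begin{Lemma}\label{lem:commute}
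Over any field, let $A=z+az^{n+1}+O(z^{n+2})$ and $W=pz^{j+1}+O(z^{j+2})$, where $n,j\ge1$. If $A$ commutes with $z+W$, or if $A^*W=W$, then $(j-n)ap=0$.
\end{Lemma}

\begin{proof}
We have $W\circ A-A'W=(j-n)ap\,z^{n+j+1}+O(z^{n+j+2})$. This settles the second case. Since $A(z+W)=A+A'W+O(z^{n+2j+1})$, the series $(z+W)\circ A-A\circ(z+W)$ has the same coefficient of $z^{n+j+1}$.
\end{proof}

\subsection{Rich sets of roots of unity}

For a set $\cD$ of roots of unity and a prime $\ell$, put
$$
S_\ell=\{s\in(\ZZ/\ell\ZZ)^\times:\ e(s/\ell)\in\cD\}.
$$

\begin{Definition}\label{def:rich}
The set $\cD$ is \emph{rich} if there is an integer $Q\ge2$ such that
\begin{enumerate}
\item for every $q>Q$, the set $\cD$ contains a root of order $q$;
\item for every prime $\ell>Q$, the ratios $s'/s$ with $s,s'\in S_\ell$ generate $(\ZZ/\ell\ZZ)^\times$.
\end{enumerate}
\end{Definition}

A rich set can be very thin. It suffices to have one root of each large composite order and two suitably chosen roots of each large prime order.

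\begin{Lemma}\label{lem:arc}
The roots of unity in a non-empty open arc form a rich set.
\end{Lemma}

\begin{proof}
The arc contains $e(J)$ for an interval $J\subset(0,1)$ of length $\delta>0$. By inclusion--exclusion, the number of integers in $qJ$ coprime to $q$ is $\delta\phi(q)+O(2^{\omega(q)})$. Here $\phi$ is Euler's function and $\omega(q)$ counts the prime divisors of $q$. This number is positive for large $q$.

If the second condition fails at $\ell$, then some non-trivial character modulo $\ell$ is constant on the integers of $\ell J$. Its sum over them has modulus at least $\delta\ell-1$. By the P\'olya--Vinogradov inequality \cite[Chapter 23]{Da}, the sum of a non-trivial character over an interval is $O(\sqrt\ell\log\ell)$. Thus $\ell$ is bounded.
\end{proof}

\subsection{Power series over $\ell$-adic fields}

Let $\CC_\ell$ be the completed algebraic closure of $\QQ_\ell$, and let $\mm=\{z\in\CC_\ell:|z|<1\}$. Let $E\subset\CC_\ell$ be the maximal unramified extension of $\QQ_\ell$, and let $\cO$ be its ring of integers. We use these standard facts.
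\begin{itemize}
\item The ring $\cO$ contains all roots of unity of order prime to $\ell$, and $E\cap\mm=\ell\cO$.
\item If $\zeta$ has order $\ell$, the Galois group of $E(\zeta)/E$ is $(\ZZ/\ell\ZZ)^\times$, acting by $\zeta\mapsto\zeta^s$.
\item Any two distinct $\ell$-th roots of unity are at distance $|\zeta-1|<1$.
\item For $r\in\ZZ_\ell$, the binomial series $(1+z)^r$ belongs to $\ZZ_\ell[[z]]$.
\end{itemize}
A series whose coefficients have absolute value at most $1$ converges on $\mm$. Evaluation on $\mm$ respects sums, products, and composition with such series without constant term. If the first nonzero coefficient has absolute value $1$, the series has no zero in $\mm\setminus\{0\}$.

The transfer of a problem over $\CC$ to an $\ell$-adic field goes back to Lech \cite{Le}. We need the following version.

\begin{Theorem}[Cassels \cite{Ca}]\label{thm:cassels}
Let $K$ be a finitely generated field extension of $\QQ$, and let $\Sigma\subset K^\times$ be finite. For infinitely many primes $\ell$ there is an embedding $K\to\QQ_\ell$ sending $\Sigma$ into $\ZZ_\ell^\times$.
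\end{Theorem}

\subsection{Collapsed tongues}\label{sec:tongues}

Let $\{h_\sigma\}_{\sigma\in U}$ be as in Theorem \ref{thm:circle}, and let $p/q$ be a reduced fraction. The derivative of $(h_\sigma+t)^q(0)$ with respect to $t$ is at least $1$. Hence there is a unique $t_{p/q}(\sigma)$ with
$$
(h_\sigma+t_{p/q}(\sigma))^q(0)=p,
$$
and it depends analytically on $\sigma$.

\begin{Definition}
The tongue $p/q$ is \emph{collapsed} if $(h_\sigma+t_{p/q}(\sigma))^q=\id+p$ for all $\sigma\in U$.
\end{Definition}

\begin{Lemma}\label{lem:tongue}
If $p/q$ is not collapsed, then for all but countably many $\sigma$ the set $\{t:\rho(h_\sigma+t)=p/q\}$ has non-empty interior.
\end{Lemma}

\begin{proof}
The analytic function $(h_\sigma+t_{p/q}(\sigma))^q(x)-x-p$ is not identically zero. So there is $x_0$ at which it vanishes only for a discrete set of $\sigma$. Fix $\sigma$ outside this set, and suppose that the value at $x_0$ is positive. For $t$ slightly smaller than $t_{p/q}(\sigma)$, the function $(h_\sigma+t)^q(x)-x-p$ is positive at $x_0$ and negative at $0$. It has a zero, so $\rho(h_\sigma+t)=p/q$. If the value at $x_0$ is negative, increase $t$ instead.
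\end{proof}

\section{Statement of results}

\subsection{Rigidity of degenerate families of germs}

Theorems \ref{thm:additive} and \ref{thm:multiplicative} come from a statement about formal series.

\begin{Theorem}\label{thm:formal}
Let $k\in\ZZ$ and $0\ne g\in z^2\CC[[z]]$. The degenerate roots of unity of the family $\lambda z+\lambda^kg(z)$ form a rich set if and only if the family is exceptional.
\end{Theorem}

If $g$ converges, a linear change of coordinate makes it holomorphic and bounded on $\DD$. The Siegel disk of $F_\lambda|_\DD$ is then the component containing $0$ of the interior of the set of points whose forward orbits stay in $\DD$, when there is such a component.

\begin{Corollary}\label{cor:dynamics}
Let $g\neq0$ be holomorphic and bounded on $\DD$, and assume that the family \eqref{eq:family} is not exceptional. Then:
\begin{enumerate}
\item The parabolic roots of unity are dense in $\SS^1$.
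\item For generic $\lambda\in\SS^1$, every punctured neighborhood of $0$ contains a periodic orbit of $F_\lambda$, and $F_\lambda$ is not linearizable.
\item For a dense set of $\lambda\in\SS^1$, the map $F_\lambda|_\DD$ has a Siegel disk compactly contained in $\DD$ and bounded by a $C^\infty$ Jordan curve.
\item Let $H_\lambda=z+O(z^2)$ be the formal solution of $H_\lambda\circ F_\lambda=\lambda H_\lambda$. Its coefficients are rational functions of $\lambda$, and their poles, taken together, are dense in $\SS^1$.
\end{enumerate}
\end{Corollary}

\subsection{Infinitesimal rigidity of the M\"obius models}

Suppose that $F^q=\id$. The perturbation $F\circ(\id+\varepsilon V)$ satisfies the same relation modulo $\varepsilon^2$ exactly when
\begin{equation}\label{eq:linearized}
\sum_{m=0}^{q-1}(F^m)^*V=0.
\end{equation}
For the models, only the variation of $c$ preserves a rich set of such relations.

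\begin{Theorem}\label{thm:infinitesimal}
Let $c\ne0$, let $V\in z^2\CC[[z]]$, and let $\cD$ be a rich set of roots of unity containing no $n$-th root of unity. Suppose that \eqref{eq:linearized} holds with $F=\lambda f_{n,c}$ for every $\lambda\in\cD$, where $q$ is the order of $\lambda$. Then $V$ is a constant multiple of $z^{n+1}$.
\end{Theorem}

\subsection{Rigidity of analytic families of circle diffeomorphisms}

The two preceding theorems combine to give the following result, from which Theorem \ref{thm:circle} will be deduced.

\begin{Theorem}\label{thm:collapsed}
Let $\{h_\sigma\}_{\sigma\in U}$ be as in Theorem \ref{thm:circle}. If the set $\{e(p/q): p/q\text{ is collapsed}\}$ is rich, then for some $n$ every $h_\sigma$ is an $n$-fold cover of a M\"obius map.
\end{Theorem}

\section{Integrality of the Taylor coefficients}

An arbitrary complex power series has no $\ell$-adic meaning. In this section we show that a rich set of degenerate roots forces all the coefficients to be $\ell$-adic integers, for a suitable prime $\ell$. A degenerate root of order $q$ determines some coefficients from earlier ones, at the cost of a division by $q$. The point is to control the division by $\ell$.

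\subsection{Descent to an unramified field}

\begin{Lemma}\label{lem:descent}
Let $\cD$ be rich, let $n\ge1$, and let $(a_j)_{j\ge1}$ be complex numbers. Assume that whenever $q$ divides $j$ there is
$P_{q,j}\in\ZZ[1/n][\lambda^{\pm1},X_1,\dots,X_{j-1}]$ such that
\begin{equation}\label{eq:recursion}
q\,a_j=P_{q,j}(\lambda,a_1,\dots,a_{j-1})
\qquad\text{for every }\lambda\in\cD\text{ of order }q.
\end{equation}
Let $\Sigma\subset\CC^\times$ be finite. Then there are a field $L\subset\CC$ containing $\Sigma$, all $a_j$ and all roots of unity, a prime $\ell>n$, and an embedding $L\subset\CC_\ell$, with the following properties.
\begin{enumerate}
\item $\Sigma\subset\ZZ_\ell^\times$, and $\cD$ contains a root of order $\ell$.
\item If $a_1,\dots,a_{j-1}\in\cO$ and $\ell\nmid j$, then $a_j\in\cO$.
\item If $a_1,\dots,a_{j-1}\in\cO$, $\ell\mid j$ and $P_{\ell,j}(1,a_1,\dots,a_{j-1})\in\mm$, then $a_j\in\cO$.
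\end{enumerate}
\end{Lemma}

\begin{proof}
Take $Q$ from Definition \ref{def:rich}. Let $K=\QQ(\Sigma,a_1,\dots,a_Q)$, and let $L$ be obtained by adjoining all roots of unity to $K$. Applying \eqref{eq:recursion} with $q=j$ for $j>Q$, we see by induction that every $a_j$ lies in $L$.

By Theorem \ref{thm:cassels}, there are a prime $\ell>\max(Q,n)$ and an embedding $K\subset\QQ_\ell$ for which the elements of $\Sigma$, and the nonzero numbers among $a_1,\dots,a_Q$, are units. Since $L/K$ is algebraic, the embedding extends to $L\subset\CC_\ell$. This gives the first property.

The second property is clear for $j\le Q$. If $j>Q$ and $\ell\nmid j$, use \eqref{eq:recursion} with $q=j$. Both $j$ and $\lambda$ are units of $\cO$, so $a_j\in\cO$.

For the third property, write
$$
P(\lambda)=P_{\ell,j}(\lambda,a_1,\dots,a_{j-1})\in\cO[\lambda^{\pm1}],
$$
and let $\zeta$ be the image of $e(1/\ell)$. Then
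$$
\ell a_j=P(\zeta^s)\qquad\text{for all }s\in S_\ell.
$$
For $s,s'\in S_\ell$, the automorphism $\zeta\mapsto\zeta^{s'/s}$ of $E(\zeta)/E$ sends $P(\zeta^s)$ to $P(\zeta^{s'})$. It therefore fixes $\ell a_j$. These automorphisms generate the Galois group, so $\ell a_j\in E$. On the other hand, $P(\zeta^s)\equiv P(1)\equiv0$ modulo $\mm$. Hence $\ell a_j\in E\cap\mm=\ell\cO$.
\end{proof}

\subsection{Integrality of degenerate families}

\begin{Proposition}\label{prop:integral}
Suppose that the degenerate roots of the family \eqref{eq:family} form a rich set, and let $\Sigma\subset\CC^\times$ be finite. Then some field containing $\Sigma$, all $a_j$ and all roots of unity embeds into $\CC_\ell$, for a prime $\ell>n$, in such a way that
$$
\Sigma\cup\{a_n\}\subset\ZZ_\ell^\times
\qquad\text{and}\qquad u\in\cO[[z]].
$$
Moreover, there is a degenerate root of order $\ell$.
\end{Proposition}

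\begin{proof}
Fix $j$, and consider the truncation
$$
T_\lambda(z)=\lambda z+\lambda^k\sum_{r<j}a_rz^{r+1}.
$$
Let $C_{q,j}(\lambda)$ be the coefficient of $z^{j+1}$ in $T_\lambda^q$. It is a universal polynomial in $\lambda^{\pm1},a_1,\dots,a_{j-1}$ with integer coefficients. The chain rule gives
\begin{equation}\label{eq:truncation}
F_\lambda^q-T_\lambda^q
=\lambda^{k+q-1}a_j\Big(\sum_{m=0}^{q-1}\lambda^{mj}\Big)z^{j+1}+O(z^{j+2}).
\end{equation}
If $\lambda$ is degenerate of order $q$ and $q\mid j$, it follows that
$$
q\,a_j=-\lambda^{1-k}C_{q,j}(\lambda).
$$
So Lemma \ref{lem:descent} applies, with the finite set $\Sigma\cup\{a_n\}$. Fix the prime and the embedding that it provides.

We prove that $a_j\in\cO$ by induction on $j$. By the lemma, it is enough to show that $C_{\ell,j}(1)\in\mm$ when $\ell\mid j$ and $a_1,\dots,a_{j-1}\in\cO$. Let $\zeta$ be degenerate of order $\ell$. By \eqref{eq:truncation},
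$$
T_\zeta^\ell=z+C_{\ell,j}(\zeta)z^{j+1}+O(z^{j+2}).
$$
Denote reduction modulo $\mm$ by a bar, and put $A=\overline{T_\zeta}$. Since $\bar\zeta=1$ and $j>n$,
$$
A=z+\bar a_nz^{n+1}+O(z^{n+2}),\qquad
A^\ell=z+\overline{C_{\ell,j}(1)}\,z^{j+1}+O(z^{j+2}).
$$
These two series commute. In the residue field we have $\bar a_n\ne0$ and $j-n=-n\ne0$. Lemma \ref{lem:commute} therefore gives $\overline{C_{\ell,j}(1)}=0$.
\end{proof}

\section{Multiplier rigidity at $\ell$-adic fixed points}

We now compute the multipliers of the fixed points that bifurcate from $0$ at $\lambda=1$.

\subsection{The multiplier identity}

The nonzero fixed points of $F_\lambda$ satisfy $\lambda+\lambda^ku(z)=1$. We solve this equation for $\lambda$. The map $\Lambda\mapsto1-\Lambda^ku$ is a $z$-adic contraction on series with constant term $1$. So there is a unique such series with
\begin{equation}\label{eq:Lambda}
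\Lambda+\Lambda^ku=1.
\end{equation}
Its coefficients lie in $\ZZ[a_1,a_2,\dots]$, and $\Lambda=1-a_nz^n+O(z^{n+1})$. Throughout, powers of $\Lambda$ are ordinary products. Formally, $z$ is a fixed point of $F_{\Lambda(z)}$ with multiplier $1+\Lambda^kzu'$.

\begin{Proposition}\label{prop:multiplier}
If the degenerate roots of the family \eqref{eq:family} form a rich set, then
\begin{equation}\label{eq:multiplier}
1+\Lambda^kzu'=\Lambda^{-n}\qquad\text{in }\CC[[z]].
\end{equation}
\end{Proposition}

\begin{proof}
Suppose that $D=1+\Lambda^kzu'-\Lambda^{-n}$ is nonzero. Apply Proposition \ref{prop:integral}, with $\Sigma$ consisting of the first nonzero coefficient of $D$. Then $u,\Lambda,D\in\cO[[z]]$, and $D$ has no zero in $\mm\setminus\{0\}$. Let $\zeta$ be a degenerate root of order $\ell$. The series $F_\zeta$ defines a self-map of $\mm$ whose $\ell$-th iterate is the identity.

\begin{Claim}
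The map $F_\zeta$ has a fixed point $z_0\in\mm\setminus\{0\}$ with $F_\zeta'(z_0)=\zeta^{-n}$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Since $a_n$ and $n$ are units, we can write $u(z)=a_nw(z)^n$ with $w\in z+z^2\cO[[z]]$. The compositional inverse of $w$ also lies in $\cO[[z]]$. Thus $w$ is a bijection of $\mm$ that preserves absolute values. Hence there is $z_0\in\mm$ with
$$
u(z_0)=(1-\zeta)\zeta^{-k},\qquad |z_0|^n=|\zeta-1|.
$$
This is a nonzero fixed point of $F_\zeta$. By the chain rule, $F_\zeta'(z_0)$ is an $\ell$-th root of unity.

We have $F_\zeta'(z_0)=1+\zeta^kz_0u'(z_0)$ and $zu'-nu\in z^{n+1}\cO[[z]]$. Therefore
$$
\big|F_\zeta'(z_0)-1-n(1-\zeta)\big|\le|z_0|^{n+1}<|\zeta-1|.
$$
Also $|\zeta^{-n}-1-n(1-\zeta)|\le|\zeta-1|^2$. So the two $\ell$-th roots of unity $F_\zeta'(z_0)$ and $\zeta^{-n}$ are at distance less than $|\zeta-1|$, and they coincide.
\end{proof}

Both $\zeta$ and $\Lambda(z_0)$ are fixed points of the map $\lambda\mapsto1-\lambda^ku(z_0)$, which is a strict contraction of $1+\mm$. Thus $\Lambda(z_0)=\zeta$. The claim now says that $D(z_0)=0$, a contradiction.
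\end{proof}

\subsection{The linearized identity}

The same argument, applied to vector fields, proves infinitesimal rigidity.

\begin{proof}[Proof of Theorem \ref{thm:infinitesimal}]
After a linear change of coordinate we may assume $c=1$. Put $f=f_{n,1}\in\ZZ[1/n][[z]]$ and $F_\lambda=\lambda f$. Write
$$
V=\sum_{j\ge1}v_jz^{j+1},\qquad V_{<j}=\sum_{r<j}v_rz^{r+1}.
$$
We must show that $D=zV'-(n+1)V$ vanishes. Suppose that it does not.

Let $-P_{q,j}(\lambda)$ be the coefficient of $z^{j+1}$ in $\sum_{m<q}(F_\lambda^m)^*V_{<j}$. It is a linear combination of $v_1,\dots,v_{j-1}$ with coefficients in $\ZZ[1/n][\lambda^{\pm1}]$. The pullback of $z^{j+1}$ by $F_\lambda^m$ begins with $\lambda^{mj}z^{j+1}$. So \eqref{eq:linearized} gives
$$
q\,v_j=P_{q,j}(\lambda)\qquad\text{whenever }\lambda\in\cD\text{ has order }q\text{ and }q\mid j.
$$
Apply Lemma \ref{lem:descent} to $(v_j)$, with $\Sigma$ consisting of the first nonzero coefficient of $D$. Let $\zeta\in\cD$ have order $\ell$.

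We first check by induction that every $v_j$ lies in $\cO$. Only the case $\ell\mid j$ needs attention. By \eqref{eq:linearized}, the series $\sum_{m<\ell}(F_\zeta^m)^*V_{<j}$ is $O(z^{j+1})$. Its reduction modulo $\mm$ is
$$
W=\sum_{m=0}^{\ell-1}(\bar f^{\,m})^*\,\overline{V_{<j}}
=-\overline{P_{\ell,j}(1)}\,z^{j+1}+O(z^{j+2}).
$$
The iterate $f^\ell=f_{n,\ell}$ reduces to the identity, so $\bar f^{\,*}W=W$. Since $f=z+\frac1nz^{n+1}+\cdots$, Lemma \ref{lem:commute} gives $P_{\ell,j}(1)\in\mm$, and hence $v_j\in\cO$. Consequently $V$ converges on $\mm$, and $D$ has no zero in $\mm\setminus\{0\}$.

Choose $z_0\in\mm\setminus\{0\}$ with $z_0^n=1-\zeta^n$. The value of $(1-z^n)^{-1/n}$ at $z_0$ is the unique $n$-th root of $\zeta^{-n}$ in $1+\mm$, namely $\zeta^{-1}$. Thus $F_\zeta(z_0)=z_0$. By Lemma \ref{lem:model}, the map $F_\zeta$ preserves the vector field
$$
Y=z\,(1-z^n/z_0^n).
$$
It follows that the pullback of the form $V\,dz/Y^2$ by $F_\zeta^m$ is $((F_\zeta^m)^*V)\,dz/Y^2$. These $\ell$ forms have the same residue at the fixed point $z_0$, and their sum is zero by \eqref{eq:linearized}. So the residue vanishes, which means that
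$$
V'(z_0)Y'(z_0)-V(z_0)Y''(z_0)=0.
$$
Here $Y'(z_0)=-n$ and $Y''(z_0)=-n(n+1)/z_0$. We obtain $D(z_0)=0$, a contradiction.
\end{proof}

\section{Classification of degenerate families}

It remains to integrate \eqref{eq:multiplier} and to derive the dynamical statements.

\subsection{Families of germs}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
For an exceptional family, all but finitely many roots of unity are degenerate by Lemma \ref{lem:model}. Conversely, assume that the degenerate roots form a rich set.

By \eqref{eq:Lambda} we have $u=(1-\Lambda)\Lambda^{-k}$. Differentiating gives
$$
\Lambda^kzu'=-z\Lambda'\,\frac{k+(1-k)\Lambda}{\Lambda}.
$$
We substitute this into \eqref{eq:multiplier} and expand in partial fractions:
\begin{equation}\label{eq:ode}
\frac nz=\Lambda'\,\frac{n\Lambda^{n-1}\big(k+(1-k)\Lambda\big)}{\Lambda^n-1}
=\Lambda'\Big(n(1-k)+\sum_{\mu^n=1}\frac{r_\mu}{\Lambda-\mu}\Big),
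\end{equation}
where $r_\mu=k+(1-k)\mu$. Note that $r_1=1$.

Suppose first that $k=1$. Then \eqref{eq:ode} says that $\Lambda^n-1$ is a constant multiple of $z^n$. Thus $\Lambda^n=1-na_nz^n$. Equation \eqref{eq:Lambda} reads $\Lambda(1+u)=1$, so
$$
z+g=z/\Lambda=f_{n,na_n}.
$$

Now suppose that $k\ne1$, and put $y=\Lambda-1=-a_nz^n+O(z^{n+1})$. Integration of \eqref{eq:ode} gives the identity of formal series
\begin{equation}\label{eq:exp}
\exp\big(n(1-k)y\big)=\frac{-a_nz^n}{y}\prod_{\mu^n=1,\ \mu\ne1}\Big(1+\frac{y}{1-\mu}\Big)^{-r_\mu}.
\end{equation}
Indeed, both sides have constant term $1$ and the same logarithmic derivative. Apply Proposition \ref{prop:integral} with a set $\Sigma$ containing $n(1-k)$, together with $\mu$ and $1-\mu$ for every $n$-th root of unity $\mu\ne1$. Then $r_\mu\in\ZZ_\ell$, and $y/z^n$ is a unit of $\cO[[z]]$. Hence the right side of \eqref{eq:exp} belongs to $\cO[[z]]$.

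Consider the coefficient of $z^{n\ell}$ on the left side. The terms $(n(1-k)y)^m/m!$ contribute elements of $\cO$ for $m<\ell$, and nothing for $m>\ell$. The term $m=\ell$ contributes a unit divided by $\ell!$. So this coefficient does not lie in $\cO$. The contradiction shows that $k\ne1$ is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dynamics}]
If an open arc contained no parabolic root, the degenerate roots would form a rich set by Lemma \ref{lem:arc}. Theorem \ref{thm:formal} excludes this, which proves the first item.

The second item follows by the classical small cycles argument. Let $\lambda_0$ be parabolic of order $q$, and let $N\ge1$. The function $F_{\lambda_0}^q(z)-z$ has an isolated multiple zero at $0$. For $\lambda\ne\lambda_0$ close to $\lambda_0$, the zero of $F_\lambda^q(z)-z$ at $0$ is simple. By Rouch\'e's theorem there is another zero, which tends to $0$ as $\lambda\to\lambda_0$. Its orbit lies in $\{0<|z|<1/N\}$ when $\lambda$ is close enough to $\lambda_0$. Thus the parameters with a periodic orbit in this punctured disk contain a dense open subset of $\SS^1$. Intersect these sets over $N$ and remove the roots of unity. The remaining parameters are not linearizable, because an irrational rotation has no nonzero periodic point.

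For the third item we use the main theorem of \cite{ABC}, which states the following. Let $f_\alpha\colon\DD\to\CC$ be holomorphic maps with $f_\alpha(z)=e(\alpha)z+O(z^2)$, for $\alpha$ in an open interval. Assume that they are Lipschitz in $\alpha$ uniformly on $\DD$, and non-linearizable for a dense set of $\alpha$. Then for some irrational $\alpha$ the Siegel disk is compactly contained in $\DD$ and its boundary is a $C^\infty$ Jordan curve. The family $F_{e(\alpha)}$ satisfies these hypotheses on every interval.

Finally, the coefficients of $H_\lambda$ are obtained recursively from Laurent polynomials in $\lambda$ by dividing by the factors $\lambda^j-\lambda$. So they are rational functions. If all of them are regular at a root of unity $\lambda_0$, then $H_{\lambda_0}$ formally linearizes $F_{\lambda_0}$, and $\lambda_0$ is degenerate. Hence every parabolic root is a pole of some coefficient.
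\end{proof}

Theorem \ref{thm:additive} is the case $k=0$ of the first two items of Corollary \ref{cor:dynamics}. Theorem \ref{thm:multiplicative} follows from the case $k=1$ and Lemma \ref{lem:model}, the identity map being $f_{1,0}$.

\subsection{Families of circle diffeomorphisms}

\begin{proof}[Proof of Theorem \ref{thm:collapsed}]
Let $\cD$ be the rich set in the statement, and take $Q$ from Definition \ref{def:rich}. Adding an analytic function of $\sigma$ to $h_\sigma$ affects neither the hypothesis nor the conclusion. So we may assume that $\varphi=h_\sigma-\id$ has mean zero for every $\sigma$. We write
$$
\varphi=\sum_{j\ne0}c_j(\sigma)e(jx),\qquad c_{-j}=\overline{c_j},\qquad c_j(0)=0,
$$
where the bar now denotes complex conjugation.

We work with Taylor series at $\sigma=0$, in the ring $\cA=C^\infty(\RR/\ZZ,\CC)[[\sigma]]$. Thus $\varphi=\sum_{d\ge1}\sigma^d\varphi_d$. For $\psi\in\cA$ and $\eta\in\sigma\cA$, the composition $\psi(x+\eta)$ means $\sum_r\psi^{(r)}\eta^r/r!$, with derivatives taken in $x$.

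For a collapsed fraction $p/q$, put $\tau=t_{p/q}(\sigma)-p/q\in\sigma\RR[[\sigma]]$. Define $\eta_m\in\sigma\cA$ by
$$
(h_\sigma+t_{p/q}(\sigma))^m(x)=x+mp/q+\eta_m.
$$
Then
\begin{equation}\label{eq:orbit}
\eta_0=0,\qquad
\eta_{m+1}=\eta_m+\tau+\varphi(x+mp/q+\eta_m),\qquad \eta_q=0.
\end{equation}

Fix $\kappa>0$ such that $\ord_\sigma c_j\ge\kappa j$ for $1\le j\le Q$. Give the monomial $\sigma^de(jx)$ the weight $d-\kappa|j|$. For $\psi\in\cA$, let $\nu(\psi)$ be the infimum of the weights of the monomials occurring in $\psi$. The series with $\nu\ge0$ form a ring, on which $\nu(\psi_1\psi_2)\ge\nu(\psi_1)+\nu(\psi_2)$. This ring is closed under differentiation, translation and $\sigma$-adic limits. Hence it is closed under the compositions in \eqref{eq:orbit}.

\begin{Claim}\label{clm:weight}
We have $\nu(\varphi)\ge0$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Assume inductively that $\varphi_{<d}=\sum_{r<d}\sigma^r\varphi_r$ has $\nu\ge0$. Let $p/q$ be collapsed. Run the recursion in \eqref{eq:orbit} with the same $\tau$ and with $\varphi_{<d}$ in place of $\varphi$. The resulting series $\eta_m^*$ have $\nu\ge0$, and
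$$
0=\eta_q\equiv\eta_q^*+\sigma^d\sum_{m=0}^{q-1}\varphi_d(x+mp/q)\pmod{\sigma^{d+1}}.
$$
The $q$-th Fourier coefficient of the last sum is $q\widehat{\varphi_d}(q)$. Therefore $\widehat{\varphi_d}(q)=0$ if $\kappa q>d$. This applies to every $q>Q$. For $1\le q\le Q$ the same conclusion holds by the choice of $\kappa$. Since $\varphi_d$ is real, we get $\nu(\sigma^d\varphi_d)\ge0$.
\end{proof}

If $c_1,\dots,c_Q$ vanish identically, then $\kappa$ can be taken arbitrarily large. The claim gives $\varphi=0$, and every $h_\sigma$ is a rotation. Otherwise, we fix from now on the rational number
$$
\kappa=\min_{1\le j\le Q}\frac{\ord_\sigma c_j}{j}.
$$

For $\beta\ge0$ and $\nu(\psi)\ge\beta$, define $[\psi]_\beta\in\CC[[z]]$ as follows. Its coefficient of $z^j$, for $j\ge0$, is the coefficient of $\sigma^{\beta+\kappa j}e(jx)$ in $\psi$, taken to be zero if $\beta+\kappa j\notin\ZZ$. If $\nu(\psi_1)\ge\beta$ and $\nu(\psi_2)\ge0$, then
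$$
[\psi_1\psi_2]_\beta=[\psi_1]_\beta\,[\psi_2]_0.
$$
Indeed, a monomial with $j<0$ has $d-\kappa j$ strictly larger than its weight, so it cannot contribute. Differentiation in $x$ corresponds to $2\pi\ii\,z\,d/dz$, and translation by $a\in\RR$ corresponds to $z\mapsto e(a)z$. By Taylor's formula, for $\eta\in\sigma\cA$ with $\nu(\eta)\ge0$,
\begin{equation}\label{eq:symbol}
[\psi(x+a+\eta)]_\beta=[\psi]_\beta\Big(e(a)\,z\exp\big(2\pi\ii[\eta]_0\big)\Big).
\end{equation}

\medskip\noindent\underline{The leading germ.}
Put $\Phi=[\varphi]_0$ and $f=z\exp(2\pi\ii\Phi)$. By the choice of $\kappa$, the series $\Phi\in z\CC[[z]]$ is nonzero. Let $p/q$ be collapsed, and put
$$
\lambda=e(p/q),\qquad z_m=\lambda^mz\exp\big(2\pi\ii[\eta_m]_0\big).
$$
Since $[\tau]_0=0$, equations \eqref{eq:orbit} and \eqref{eq:symbol} give $z_{m+1}=\lambda f(z_m)$ and $z_q=z_0=z$. Thus every $\lambda\in\cD$ is degenerate for the family $\lambda f$. By Theorem \ref{thm:formal}, there are $n\ge1$ and $c\ne0$ with
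$$
f=f_{n,c},\qquad\text{that is,}\qquad 2\pi\ii\,\Phi=-\tfrac1n\log(1-cz^n).
$$
By Lemma \ref{lem:model}, the set $\cD$ contains no $n$-th root of unity.

\medskip\noindent\underline{The comparison family.}
Put $b(\sigma)=2\pi\ii n\,c_n(\sigma)=c\sigma^{\kappa n}+O(\sigma^{\kappa n+1})$. For small real $\sigma$, define $\tilde h_\sigma=\id+\tilde\varphi$ by
$$
\tilde\varphi=\frac1{2\pi\ii n}\Big(\log\big(1-\bar b\,e(-nx)\big)-\log\big(1-b\,e(nx)\big)\Big).
$$
This is an $n$-fold cover of the M\"obius map $Z\mapsto(Z-\bar b)/(1-bZ)$. The function $\tilde\varphi$ is real, has mean zero, and has $n$-th Fourier coefficient $c_n$. Moreover, $\nu(\tilde\varphi)\ge0$ and $[\tilde\varphi]_0=\Phi$.

An automorphism of $\DD$ without fixed points on the circle is conjugate to a rotation. Hence every $p/q\notin\frac1n\ZZ$ is collapsed for $\{\tilde h_\sigma\}$. In particular, whenever $e(p/q)\in\cD$, the equations \eqref{eq:orbit} hold for $\tilde\varphi$, with corresponding series $\tilde\tau$ and $\tilde\eta_m$. They give $[\tilde\eta_m]_0=[\eta_m]_0$.

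\begin{Claim}\label{clm:equal}
We have $\varphi=\tilde\varphi$ in $\cA$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Suppose that $\psi=\varphi-\tilde\varphi\ne0$, and put $\beta=\nu(\psi)\ge0$. The possible weights form a discrete set because $\kappa$ is rational. As $\psi$ is real with mean zero, the weight $\beta$ is attained by a monomial with $j>0$. So $\chi=[\psi]_\beta$ is nonzero. Since $[\psi]_0=0$, we have $\beta>0$. The coefficients of $z^0$ and $z^n$ in $\chi$ vanish.

Fix $\lambda=e(p/q)\in\cD$, and put
$$
\xi_m=\eta_m-\tilde\eta_m,\qquad \delta=\tau-\tilde\tau,\qquad
\gamma=\min\{\beta,\nu(\delta)\}>0.
$$
Subtracting the two recursions, and writing $x_m=x+mp/q$, we obtain
$$
\xi_{m+1}=\xi_m+\delta+\psi(x_m+\eta_m)
+\sum_{r\ge1}\frac{\xi_m^r}{r!}\,\tilde\varphi^{(r)}(x_m+\tilde\eta_m).
$$
By induction $\nu(\xi_m)\ge\gamma$, and the terms with $r\ge2$ have $\nu\ge2\gamma>\gamma$. Put $X_m=[\xi_m]_\gamma$. Using \eqref{eq:symbol} and $1+2\pi\ii z\Phi'=zf'/f$, we find
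\begin{equation}\label{eq:variation}
X_{m+1}=\frac{z_mf'(z_m)}{f(z_m)}\,X_m+[\delta]_\gamma+[\psi]_\gamma(z_m),
\qquad X_0=X_q=0.
\end{equation}
Here $[\delta]_\gamma$ is a constant, namely the coefficient of $\sigma^\gamma$ in $\delta$. Setting $z=0$ in \eqref{eq:variation} gives $q[\delta]_\gamma=0$. Thus $\nu(\delta)>\gamma$, and so $\gamma=\beta$.

Now put $F=\lambda f$ and
$$
V=\chi\,f/f'=z(1-cz^n)\chi\in z^2\CC[[z]].
$$
The vector field $V$ does not depend on $\lambda$. Multiplying \eqref{eq:variation} by $z_{m+1}=F(z_m)$ gives
$$
z_{m+1}X_{m+1}=F'(z_m)\big(z_mX_m+V(z_m)\big).
$$
Divide by $(F^{m+1})'(z)$ and sum over $0\le m<q$. Since $z_m=F^m(z)$ and $X_0=X_q=0$, the result is \eqref{eq:linearized}. By Theorem \ref{thm:infinitesimal}, $V=Cz^{n+1}$ for a constant $C$, and hence $\chi=Cz^n/(1-cz^n)$. The coefficient of $z^n$ in $\chi$ is zero, so $\chi=0$. This is a contradiction.
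\end{proof}

By Claim \ref{clm:equal} and analyticity, $h_\sigma=\tilde h_\sigma$ for small $\sigma$. The analytic identity
$$
e(nh_\sigma(x))\big(1-b(\sigma)e(nx)\big)=e(nx)-\overline{b(\sigma)}
$$
therefore holds on all of $U\times\RR$. If $|b(\sigma)|=1$, it would force $h_\sigma$ to be constant. Since $b(0)=0$, we have $|b|<1$ throughout $U$. So every $h_\sigma$ is an $n$-fold cover of a M\"obius map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
In the first alternative, each function $t\mapsto\rho(h_\sigma+t)$ is continuous and has at most $n$ plateaus per period. It is then not a devil's staircase, so the alternatives exclude each other.

Suppose that the first alternative fails. By Theorem \ref{thm:collapsed} and Lemma \ref{lem:arc}, the fractions that are not collapsed are dense in $\RR$. By Lemma \ref{lem:tongue}, for $\sigma$ outside a countable set, the function $t\mapsto\rho(h_\sigma+t)$ has a plateau at each of these fractions. Fix such a $\sigma$ and an open interval of values of $t$. Either the rotation number is constant on this interval, or its image contains one of these fractions in its interior. In the latter case, monotonicity shows that the interval contains the corresponding plateau. Thus the rotation number is locally constant on a dense open set.
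\end{proof}

\end{document}
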